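\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\Web}[1]{#1\textup{-}\mathbf{Web}}
\newcommand{\ff}[1]{N^{\underline{#1}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Kar}{Kar}
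\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\newcommand{\web}[1]{\,\begin{tikzpicture}[scale=0.35,baseline=-0.6ex,thick]#1\end{tikzpicture}\,}

\title{Webs of Types E and F}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We present the tensor categories of representations of the complex groups $F_4$, $E_6$, $E_7$, and $E_8$ by generators and relations. The relations are the local ones found by Cvitanovi\'c, each with at most six boundary points, and we prove that no others are needed. Each of these diagrammatic categories lies in a one-parameter family. We show that all four families vanish outside a finite set of parameters. In particular, the tensor category conjectured by Deligne to interpolate the exceptional series does not exist.
\end{abstract}

\maketitle

\section{Introduction}

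\subsection{Background}

A central problem in the theory of webs, going back to Kuperberg \cite{Ku}, is to present the representation categories of simple Lie algebras and superalgebras by generators and relations. For the infinite families much is known; see \cite{CKM,LZ,BERT,BK}. The treatment of type P by Davidson, Kujawa, and Muth \cite{DKM}, which builds on \cite{Co}, shows the typical shape of the answer. One diagrammatic category, defined by a few local relations, maps fully to $\mathfrak p(n)$-modules for every $n$. The kernel is generated by a further relation whose size grows with $n$.

Among the exceptional Lie algebras, $G_2$ was settled in \cite{Ku}. For each of $F_4$, $E_6$, $E_7$, and $E_8$, Cvitanovi\'c \cite{Cv} found local relations which depend on a parameter. For example, in type $F_4$ the diagrams are trivalent graphs, and in our normalization the relations are
\[
\web{\draw (0,0) circle (0.8);}=3m+2,\qquad
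\web{\draw (0,0.4) circle (0.6); \draw (0,-0.2)--(0,-1);}=0,
\]
\[
\web{\draw (-1,-1)--(0,-0.4)--(1,-1) (0,-0.4)--(0,0.4) (-1,1)--(0,0.4)--(1,1);}
+\web{\draw (-1,-1)--(-0.4,0)--(-1,1) (-0.4,0)--(0.4,0) (1,-1)--(0.4,0)--(1,1);}
+\web{\draw (-1,-1)--(1,1) (1,-1)--(-1,1) (-0.6,-0.6)--(0.6,-0.6);}
=\web{\draw (-0.8,-1) arc (180:0:0.8); \draw (-0.8,1) arc (180:360:0.8);}
+\web{\draw (-0.6,-1)--(-0.6,1) (0.6,-1)--(0.6,1);}
+\web{\draw (-1,-1)--(1,1) (1,-1)--(-1,1);},
\]
with $m=8$ for $F_4$ itself. Two questions arise from the comparison with type P.

First, is there a nonzero category for generic $m$? For the $E_8$ family this is predicted by Deligne's conjecture on the exceptional series \cite{De2}, which is closely tied to Vogel's work \cite{Vo} and is supported by calculations in low degrees \cite{CdM}. Thurston \cite{Th} showed that the $F_4$ and $E_6$ families have only finitely many points, and this cast doubt on the conjecture. See \cite{MST} for a recent account.

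Second, which further relations are needed at $m=8$? Gandhi, Savage, and Zainoulline \cite{GSZ} constructed a full functor from such a diagrammatic category to representations of $F_4$ and left its faithfulness open. As far as we know, in none of the four types had it been shown even that the local relations evaluate every closed diagram.

This paper answers both questions. There is no generic category, and no further relation is needed.

\subsection{Main Results on Webs}

Let $X$ be one of $F_4$, $E_6$, $E_7$, $E_8$. In Sections \ref{S:F4}--\ref{S:E8} we define a symmetric monoidal category $\Web{X}_m$ by generators and relations. An \emph{$X$-structure with parameter $m$} in a tensor category is an object equipped with morphisms which satisfy these relations. Call $m\in\CC$ \emph{admissible} if it is not a nonpositive rational number. All of our results follow from the next theorem.

\begin{theorem}\label{T:split}
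There are finite-dimensional complex vector spaces $V_{X,m}$, for $m\in\{1,2,4,8\}$, equipped with tensors and having the following property. Suppose that $m$ is admissible and that a nonzero tensor category $\cC$ contains an $X$-structure $V$ with parameter $m$. Then $m\in\{1,2,4,8\}$, and there is a faithful tensor functor $\cC\to\cC'$ under which $V$ becomes isomorphic, as a structure, to $V_{X,m}\otimes\one$.
\end{theorem}

Here tensor categories need not be abelian, and their morphism spaces need not be finite-dimensional. So the theorem applies to the web categories themselves.

\begin{theorem}\label{T:vanish}
The category $\Web{X}_m$ is zero for every admissible $m\notin\{1,2,4,8\}$. It is nonzero for only finitely many $m\in\CC$.
\end{theorem}

For $F_4$ and $E_6$ the finiteness is Thurston's theorem. For $E_8$ it disproves Deligne's conjecture; see Corollary \ref{C:Deligne}.

\subsection{Main Results on Representations of the Exceptional Groups}

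Let $G_{X,m}$ be the group of linear automorphisms of $V_{X,m}$ which fix its tensors. Its Lie algebra and the dimension of $V_{X,m}$ are given by Freudenthal's magic square:
\[
\begin{array}{c|cccc}
X&m=1&m=2&m=4&m=8\\ \hline
F_4&\mathfrak{so}_3,\ 5&\mathfrak{sl}_3,\ 8&\mathfrak{sp}_6,\ 14&\mathfrak f_4,\ 26\\
E_6&\mathfrak{sl}_3,\ 6&\mathfrak{sl}_3\times\mathfrak{sl}_3,\ 9&\mathfrak{sl}_6,\ 15&\mathfrak e_6,\ 27\\
E_7&\mathfrak{sp}_6,\ 14&\mathfrak{sl}_6,\ 20&\mathfrak{so}_{12},\ 32&\mathfrak e_7,\ 56\\
E_8&\mathfrak f_4,\ 52&\mathfrak e_6,\ 78&\mathfrak e_7,\ 133&\mathfrak e_8,\ 248
\end{array}
\]
For $m=8$ the group is the simply connected group of type $X$, and $V_{X,8}$ is a nontrivial module of the least dimension.

\begin{theorem}\label{T:equiv}
For $m\in\{1,2,4,8\}$, evaluation on $V_{X,m}$ is a fully faithful functor $\Web{X}_m\to\Rep G_{X,m}$. It induces an equivalence of symmetric monoidal categories
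\[
\Kar(\Web{X}_m)\xrightarrow{\ \cong\ }\Rep G_{X,m}.
\]
\end{theorem}

The main content is faithfulness, which is a second fundamental theorem of invariant theory for the exceptional groups. For instance, every identity among the $E_8$-invariant tensors on the adjoint module follows from the axioms of a metric Lie algebra and the values of $\tr(1)$, $\tr(\ad_x^2)$, and $\tr(\ad_x^4)$.

The proof descends along the chain
\[
E_8\rightsquigarrow E_7\rightsquigarrow E_6\rightsquigarrow F_4\rightsquigarrow\text{composition algebras}.
\]
At each step we formally adjoin vectors to the category and pass to their stabilizer. The essential point is that no morphism is killed in the process. This reduces to the nonvanishing of an infinite sequence of scalars, which we compute from the local relations alone. At the bottom of the chain, Hurwitz's doubling argument forces $m\in\{1,2,4,8\}$.

Several ingredients are borrowed. Splitting an object by a faithful extension of scalars is Deligne's method \cite[Section 7]{De1}. The chain of stabilizers is that of the magic triangle \cite{Cv,DG}. The algebra in the individual steps is classical for vector spaces \cite{Ca,SV,Br,YA,CSUW}, and Rost \cite{Ro} gave a diagrammatic proof of Hurwitz's restriction on the dimension. For the actual groups, our scalars are known $b$-functions \cite{Ki} and dimensions of Cartan powers \cite{LM}. What is new is that these formulas hold in the universal categories, where no positivity or finiteness is available, and that they make the descent faithful.

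\subsection{Future Work}

We do not determine which nonpositive rational parameters give nonzero categories. These include the values $m=0,-\frac23,-1,-\frac43$ at which the $E_8$ family meets $D_4$, $G_2$, $A_2$, $A_1$. Our results are for $q=1$ and characteristic zero, and it is natural to ask whether the quantum relations of \cite{SW,MST} are also complete. The exceptional Lie superalgebras are a further open case. As in type P, their module categories are not semisimple.

\subsection{Conventions}

A \emph{tensor category} is an essentially small, $\CC$-linear, additive, idempotent complete, rigid symmetric monoidal category. The ring $\End(\one)$ may be any commutative $\CC$-algebra. Tensor functors are linear and symmetric monoidal, and an \emph{extension} is a faithful tensor functor. We write $\Kar$ for the additive idempotent completion and $\Rep$ for finite-dimensional rational representations.

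Traces and dimensions are categorical, so they lie in $\End(\one)$. We write $\ptr$ for the partial trace over the last tensor factor. An \emph{orthogonal object} is an object with a nondegenerate symmetric form $(\,,)$. Its cup is written $\sum x_i\otimes x^i$, and $f^T$ denotes a transpose. Finally, $\ff{k}=N(N-1)\cdots(N-k+1)$. \emph{The parameter $m$ is assumed admissible in all lemmas and propositions.}

\section{Extensions of Tensor Categories}

\subsection{Generic Vectors}\label{SS:generic}

Let $\cC$ be a tensor category. Let $\hat\cC$ be the abelian category of linear functors from $\cC^{\mathrm{op}}$ to vector spaces, with the Day convolution. It contains $\cC$ as a full subcategory and its tensor product preserves colimits. Infinite sums, images, and quotients are formed in $\hat\cC$.

For a commutative algebra $A$ in $\hat\cC$, let $\cC_A$ be the tensor category of $A$-modules which are summands of some $A\otimes Y$ with $Y\in\cC$. There is a tensor functor $\cC\to\cC_A$, and
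\[
\Hom_{\cC_A}(Y,Y')=\Hom_{\hat\cC}(Y,A\otimes Y').
\]

A \emph{vector} of $V$ is a morphism $x\colon\one\to V$, and we write $x\in V$. If $A=S(V^*)$, then coevaluation defines the \emph{generic vector} $x\in V$ in $\cC_A$. A morphism $g\colon V^{\otimes k}\to Y$ satisfies $g(x,\dots,x)=0$ if and only if its symmetrization is zero. For independent generic vectors, $g(x_1,\dots,x_k)=0$ if and only if $g=0$.

We may therefore write relations as polynomial identities in generic vectors. Such an identity stands for its full polarization, which is an equality of morphisms, and it then holds for all vectors after applying any tensor functor. In this way we calculate as in ordinary multilinear algebra. Likewise, $S(V^*)$ carries the usual differential operators with constant coefficients, and they obey the Leibniz rule. An endomorphism annihilated by a polynomial with distinct complex roots splits its object into eigenspaces.

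\subsection{Adjoining Vectors}

\begin{lemma}\label{L:localize}
\begin{enumerate}
\item Let $A$ be a commutative algebra in $\hat\cC$ and let $z\colon\one\to A$. Suppose that for every $N\ge0$ there is a morphism $\phi_N\colon A\to\one$ with $\phi_N(z^N)\in\CC^\times$. Then $\cC\to\Kar(\cC_A[z^{-1}])$ is an extension.
\item Every nonconstant monic polynomial over $\End(\one)$ has a root in some extension.
\end{enumerate}
\end{lemma}

\begin{proof}
If a morphism $g$ of $\cC$ dies in $\cC_A[z^{-1}]$, then $z^N\otimes g=0$ for some $N$. Applying $\phi_N$ gives $g=0$. For (2), let $R=\End(\one)$, let $P$ be the polynomial, and tensor all morphism spaces with the free $R$-module $R[\lambda]/(P)$.
\end{proof}

\begin{lemma}\label{L:bfunction}
Let $F$ and $F^*$ be forms of degree $k>0$ on $V$ and $V^*$. Suppose that $F^*(\partial)F^N=b(N)F^{N-1}$ with $b(N)\in\CC^\times$ for all $N\ge1$. Then in some extension there is $u\in V$ with $F(u)=1$.

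In particular, an orthogonal object whose dimension lies in $\CC\setminus\{0,-2,-4,\dots\}$ has a unit vector in some extension.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:localize}(1) with $A=S(V^*)$ and $z=F$, taking $\phi_N=F^*(\partial)^N$ in degree $kN$ and zero in other degrees. Then divide the generic vector by a $k$th root of the unit $z$. For an orthogonal object take $F=(x,x)$. The Laplacian satisfies $\Delta F^N=2N(2N-2+\dim V)F^{N-1}$.
\end{proof}

\subsection{Composition Algebras}

Let $D_1\subset D_2\subset D_4\subset D_8=\OO$ be the complex composition algebras, each the Cayley--Dickson double of the one before.

\begin{proposition}\label{P:Hurwitz}
Let $C$ be an orthogonal object of dimension $m$ in a nonzero tensor category. Suppose $C$ has a product with an identity $1$ such that $(1,1)=1$ and $(xy,xy)=(x,x)(y,y)$. Then $m\in\{1,2,4,8\}$, and $C\cong D_m\otimes\one$ in some extension.
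\end{proposition}

\begin{proof}
Put $\bar x=2(x,1)1-x$. Polarization and nondegeneracy give the usual identities \cite[Chapter 1]{SV}:
\begin{gather*}
(xy,z)=(y,\bar xz)=(x,z\bar y),\qquad \overline{xy}=\bar y\bar x,\\
x(\bar yz)+y(\bar xz)=2(x,y)z=(zx)\bar y+(zy)\bar x.
\end{gather*}
Suppose $D_k\otimes\one$ is embedded isometrically in $C$ as a unital subalgebra, and let $M$ be its orthogonal complement. For $a,b\in D_k$ and $y\in M$ these identities give $ay=y\bar a\in M$ and
\begin{equation}\label{E:double}
a(by)=(ba)y,\qquad (ay)b=(a\bar b)y,\qquad (ay)(by)=-(y,y)\bar ba.
\end{equation}
If $k\le4$ and $y$ is a unit vector, then $D_k\oplus D_ky$ is thus a copy of $D_{2k}$.

Start with $k=1$. As long as $k\le4$ and $k\ne m$, the number $\dim M=m-k$ is not in $\{0,-2,\dots\}$. Indeed, the only admissible exception is $(k,m)=(4,2)$, and then we would have stopped at $k=2$. So Lemma \ref{L:bfunction} lets us double. We end with $k=8$ or with $k=m\le4$, and it remains to prove that $M=0$.

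Suppose $k=8$. By \eqref{E:double}, left multiplication is a unital antihomomorphism from $\OO$ to the associative algebra $\End(M)$. Since $\OO$ is simple and not associative, this map is zero. Hence $M=0$ and $m=8$.

Suppose $k=m\le4$. For $a\in1^\perp$ let $\gamma_a$ be left multiplication, so that $\gamma_a^T=-\gamma_a$ and $\gamma_a^2=-(a,a)$. Let $\gamma^{(j)}$ be the antisymmetrized product of $j$ such operators. Summing over the cup of $1^\perp$, the Clifford relation gives
\begin{gather*}
\sum\gamma_{x_i}^T\gamma^{(j)}\gamma_{x^i}=(-1)^j(m-1-2j)\gamma^{(j)},\\
\sum\gamma_{x_i}\gamma^{(j+1)}(x^i,-)=-(m-1-j)\gamma^{(j)}.
\end{gather*}
Right multiplication satisfies $R_xR_x^T=(x,x)$, so $\tr(R_x^TBR_x)=(x,x)\tr B$. For $B=B^T$ this says that $B+\sum\gamma_{x_i}^TB\gamma_{x^i}=\tr B$. Taking $B=\gamma^{(3)}$ yields
\[
(8-m)\gamma^{(3)}=\tr\gamma^{(3)}.
\]
Let $y\in M$ be generic. If $m=4$, choose orthonormal $a,b\in D_4\cap1^\perp$. Then $\gamma_a\gamma_b\gamma_y$ is a scalar, so $a(by)\in M$ is a multiple of $1$, and $y=0$. If $m\le2$, taking traces gives $\tr\gamma^{(3)}=0$. Hence $\gamma^{(3)}=0$, and then $\gamma^{(2)}=0$ by contraction. For $m=2$ this gives $ay=0$ for a unit vector $a\in D_2\cap1^\perp$, so $y=0$. For $m=1$ one more contraction gives $\gamma_y=0$, so $y=0$.
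\end{proof}

\section{The \texorpdfstring{$\Web{F_4}$}{F4-Web} Category}\label{S:F4}

\subsection{Definition of \texorpdfstring{$\Web{F_4}$}{F4-Web}}

In each of our four definitions, the category is the $\CC$-linear symmetric monoidal category with the listed generators and relations. A nondegenerate pairing means a cap and a cup satisfying the zigzag identities. Identities are read as in Section \ref{SS:generic}.

\begin{definition}
The category $\Web{F_4}_m$ is generated by an orthogonal object $V$ and a symmetric trilinear form. Write the latter as $(xy,z)$, where $xy=L_xy$ is a commutative product. The relations are
\begin{equation}\label{E:F4}
\dim V=3m+2,\qquad \tr L_x=0,\qquad (x^2,x^2)=(x,x)^2.
\end{equation}
\end{definition}

The last relation polarizes to the one drawn in the introduction:
\begin{equation}\label{E:F4pol}
(xy,zw)+(xz,yw)+(xw,yz)=(x,y)(z,w)+(x,z)(y,w)+(x,w)(y,z).
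\end{equation}

\subsection{Adjoining an Idempotent}

\begin{lemma}\label{L:idempotent}
In some extension, an $F_4$-structure has a vector $u$ with $u^2=u$ and $(u,u)=1$.
\end{lemma}

\begin{proof}
Let $x$ be generic and put $p=(x,x)$, $r=(x^2,x)$, and $z=p^3-r^2$. The gradients of $p$ and $r$ are $2x$ and $3x^2$, and $\Delta r=6\tr L_x=0$. So \eqref{E:F4} gives $(\nabla z,\nabla z)=36p^2z$ and $\Delta z=18(m+1)p^2$. Therefore
\[
\Delta z^N=18N(2N+m-1)\,p^2z^{N-1}.
\]
Let $\phi\colon S(V^*)\to\one$ be the Gaussian integral, which is $\Delta^k/(2^kk!)$ in degree $2k$ and zero in odd degrees. For $F$ of degree $n$ it satisfies $\phi(\Delta F)=n\phi(F)$ and $\phi(pF)=(n+\dim V)\phi(F)$. Hence
\[
\phi(z^N)=3(2N+m-1)(6N+3m-2)(6N+3m-4)\,\phi(z^{N-1}),
\]
and $\phi(z^N)\in\CC^\times$ for all $N$.

By Lemma \ref{L:localize} we may invert $z$ and adjoin a root $\lambda$ of $4\lambda^3-3p\lambda-r$. Since $z=(p-\lambda^2)(4\lambda^2-p)^2$, the element $4\lambda^2-p$ is a unit. From \eqref{E:F4pol} we get $xx^2=px$ and $x^2x^2=2rx-px^2$. It follows that $u=(x^2+2\lambda x)/(4\lambda^2-p)$ has the required properties.
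\end{proof}

\subsection{Splitting in Type \texorpdfstring{$F_4$}{F4}}

\begin{proposition}\label{P:F4}
Theorem \ref{T:split} holds for $X=F_4$.
\end{proposition}

\begin{proof}
Adjoin $u$ as in Lemma \ref{L:idempotent}. Putting $u$ twice into \eqref{E:F4pol} gives $2L_u^2+L_u=1$ on $u^\perp$. Thus $u^\perp=U\oplus S$ is the orthogonal sum of eigenspaces with eigenvalues $-1$ and $\frac12$. Since $\tr L_u=0$, we have $\dim U=m+1$ and $\dim S=2m$.

Putting $u$ once into \eqref{E:F4pol} shows that $(xy,z)$ vanishes on three eigenvectors in $u^\perp$ unless their eigenvalues sum to zero. Hence the whole structure is determined by the forms on $U$ and $S$ and by the symmetric operators $\gamma_a=\frac2{\sqrt3}L_a|_S$ for $a\in U$. Define $\mu\colon S\otimes S\to U$ by $(\mu(s,s'),a)=(\gamma_as,s')$. Then
\[
a^2=-(a,a)u,\qquad s^2=\tfrac12(s,s)u+\tfrac{\sqrt3}2\mu(s,s).
\]
Evaluating \eqref{E:F4pol} at $(a,a,s,s)$ and $(s,s,s,s)$ gives
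\begin{equation}\label{E:Clifford}
\gamma_a^2=(a,a),\qquad (\mu(s,s),\mu(s,s))=(s,s)^2.
\end{equation}

Use Lemma \ref{L:bfunction} to adjoin a unit vector $a_0\in U$, and let $C$ be its complement in $U$. Write $S=S^+\oplus S^-$ for the eigenspaces of $\gamma_{a_0}$. The operator $L_{a_0}$ has trace zero on $V$ and on $\one u\oplus U$, hence on $S$. So $C$, $S^+$, and $S^-$ all have dimension $m$. For $a\in C$ the operator $\gamma_a$ exchanges $S^+$ and $S^-$. For $s=s_++s_-$ we have
\[
\mu(s,s)=\big((s_+,s_+)-(s_-,s_-)\big)a_0+2\mu(s_+,s_-),\qquad \mu(s_+,s_-)\in C.
\]
So \eqref{E:Clifford} shows that $\mu(s_+,s_-)$ has squared length $(s_+,s_+)(s_-,s_-)$.

Now adjoin unit vectors $a_1\in C$ and $s_0\in S^+$. The map $\alpha_-\colon C\to S^-$, $a\mapsto\gamma_as_0$, preserves the forms, and so does its transpose $\mu(s_0,-)$. Hence $\alpha_-$ is an isometric isomorphism, as is $\alpha_+=\gamma_{a_1}\alpha_-\colon C\to S^+$. The product
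\[
a\cdot b=\alpha_-^{-1}(\gamma_a\alpha_+b)
\]
on $C$ is multiplicative for the form and has identity $a_1$. By Proposition \ref{P:Hurwitz}, $m\in\{1,2,4,8\}$ and we may assume $C=D_m\otimes\one$. Then
\[
V=\one u\oplus\one a_0\oplus C\oplus\alpha_+C\oplus\alpha_-C,\qquad (\gamma_a\alpha_+b,\alpha_-c)=(a\cdot b,c).
\]
Thus all structure constants are complex numbers depending only on $m$. They define $V_{F_4,m}$.
\end{proof}

\section{The \texorpdfstring{$\Web{E_6}$}{E6-Web} Category}

\subsection{Definition of \texorpdfstring{$\Web{E_6}$}{E6-Web}}

\begin{definition}
The category $\Web{E_6}_m$ is generated by objects $V$ and $V^*$ with a nondegenerate pairing $\langle\xi,x\rangle$, and by symmetric trilinear forms on $V$ and on $V^*$. Write these as $\langle x\times y,z\rangle$ and $\langle\xi,\eta\times\zeta\rangle$. Put
\[
x^\#=\tfrac12x\times x,\quad \xi^\#=\tfrac12\xi\times\xi,\quad c(x)=\tfrac13\langle x^\#,x\rangle,\quad c^*(\xi)=\tfrac13\langle\xi,\xi^\#\rangle.
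\]
The relations are
\begin{gather}
\dim V=3m+3,\qquad \tr\big(y\mapsto\xi\times(x\times y)\big)=(m+2)\langle\xi,x\rangle,\label{E:E6trace}\\
x^{\#\#}=c(x)x,\qquad \xi^{\#\#}=c^*(\xi)\xi.\label{E:E6adj}
\end{gather}
\end{definition}

\subsection{Implied Relations for \texorpdfstring{$\Web{E_6}$}{E6-Web}}

Polarizing \eqref{E:E6adj} gives the following identities and their duals:
\begin{align}
x^\#\times(x\times y)&=c(x)y+\langle x^\#,y\rangle x,\label{E:A1}\\
(x\times y)^\#+x^\#\times y^\#&=\langle x^\#,y\rangle y+\langle y^\#,x\rangle x.\label{E:A2}
\end{align}

\begin{lemma}\label{L:Cayley}
We have $c^*(\partial)c^N=N(N+\frac m2)(N+m)\,c^{N-1}$.
\end{lemma}

\begin{proof}
The gradient of $c$ is $x^\#$ and its Hessian is $x\times-$. Also $c^*(x^\#)=c^2$ by \eqref{E:E6adj}. The Leibniz rule and \eqref{E:E6trace} now give
\[
c^*(\partial)c^N=\Big(\ff3+\tfrac32(m+2)\ff2+\tfrac16(m+2)(3m+3)N\Big)c^{N-1},
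\]
and the coefficient factors as stated.
\end{proof}

\subsection{Splitting in Type \texorpdfstring{$E_6$}{E6}}

\begin{proposition}\label{P:E6}
Theorem \ref{T:split} holds for $X=E_6$.
\end{proposition}

\begin{proof}
By Lemmas \ref{L:bfunction} and \ref{L:Cayley} we may adjoin $u\in V$ with $c(u)=1$. Put $\omega=u^\#$. Then $\omega^\#=u$, $\langle\omega,u\rangle=3$, and $c^*(\omega)=1$. Decompose $V=\one u\oplus V_0$ and $V^*=\one\omega\oplus V_0^*$, where $V_0=\ker\omega$ and $V_0^*=\ker u$.

By \eqref{E:A1} and its dual, $\varphi(y)=-u\times y$ is an isomorphism $V_0\to V_0^*$ with inverse $\eta\mapsto-\omega\times\eta$. So $(y,z)=\langle\varphi y,z\rangle$ makes $V_0$ an orthogonal object of dimension $3m+2$. Define a product on $V_0$ by $(y^2,z)=\sqrt6\,\langle y^\#,z\rangle$. For $y\in V_0$ we then have
\begin{equation}\label{E:sharp}
y^\#=-\tfrac16(y,y)\omega+\tfrac1{\sqrt6}\varphi(y^2),\qquad
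\omega\times y^\#=-\tfrac13(y,y)u-\tfrac1{\sqrt6}y^2.
\end{equation}
Consequently
\[
0=2\langle\omega,y^{\#\#}\rangle=\langle y^\#,\omega\times y^\#\rangle=\tfrac16(y,y)^2-\tfrac16(y^2,y^2).
\]
The operator $\omega\times(y\times-)$ sends $u$ to $y$, and its diagonal block on $V_0$ is $-\frac2{\sqrt6}L_y$. So \eqref{E:E6trace} gives $\tr L_y=0$. Thus $V_0$ is an $F_4$-structure with parameter $m$, and we may split it by Proposition \ref{P:F4}.

The $F_4$-structure determines both trilinear forms. For $V$ this follows from $u^\#=\omega$, $u\times y=-\varphi y$, and \eqref{E:sharp}. For $V^*$ we have $\omega^\#=u$ and $\omega\times\varphi y=-y$, while \eqref{E:A2} with $x=u$ gives $(\varphi y)^\#=-\frac16(y,y)u+\frac1{\sqrt6}y^2$. These formulas define $V_{E_6,m}$.
\end{proof}

\section{The \texorpdfstring{$\Web{E_7}$}{E7-Web} Category}

\subsection{Definition of \texorpdfstring{$\Web{E_7}$}{E7-Web}}

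\begin{definition}
The category $\Web{E_7}_m$ is generated by an object $V$ with a nondegenerate skew form $(x|y)$ and a symmetric quadrilinear form $q$. Define $T$ and $d$ by
\[
(T(x,y,z)|w)=q(x,y,z,w),\qquad d_{x,y}z=T(x,y,z)+(x|z)y+(y|z)x.
\]
The relations are
\begin{gather}
\dim V=6m+8,\qquad \tr(d_{x,y}d_{z,w})=-2(m+4)(d_{x,y}z|w),\label{E:E7trace}\\
q(d_{x,x}y,y,y,y)=0.\label{E:E7inv}
\end{gather}
\end{definition}

\subsection{Implied Relations for \texorpdfstring{$\Web{E_7}$}{E7-Web}}

Each operator $D=d_{x,x'}$ annihilates the skew form by construction, and annihilates $q$ by \eqref{E:E7inv}. Hence
\begin{equation}\label{E:der}
[D,d_{y,z}]=d_{Dy,z}+d_{y,Dz}.
\end{equation}
Put $\hat x=T(x,x,x)=d_{x,x}x$ and $Q=q(x,x,x,x)=(\hat x|x)$. Taking $D=d_{x,x}$ and $y=z=x$ in \eqref{E:der} gives $d_{x,\hat x}=0$. Applying this to $x$ gives $T(x,x,\hat x)=-Qx$, so $d_{x,x}\hat x=-3Qx$. Now take $y=x$ and $z=\hat x$ in \eqref{E:der}. Altogether,
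\begin{equation}\label{E:hat}
d_{x,\hat x}=0,\quad d_{\hat x,\hat x}=3Q\,d_{x,x},\quad q(x,x,\hat x,\hat x)=Q^2,\quad q(\hat x,\hat x,\hat x,\hat x)=9Q^3.
\end{equation}

Let $\partial$ be the $V$-valued gradient, defined by $(\partial F|y)=dF(y)$.

\begin{lemma}\label{L:quartic}
We have
\[
q(\partial,\partial,\partial,\partial)Q^N=288\,N(2N+m+1)(2N+2m+1)(2N+3m+2)\,Q^{N-1}.
\]
\end{lemma}

\begin{proof}
Give $V\otimes V$ the symmetric form $\{x\otimes y,z\otimes w\}=(x|z)(y|w)$, and define an operator $\sq$ by $\{\sq(x\otimes y),z\otimes w\}=q(x,y,z,w)$. Identify $x\otimes y$ with the operator $z\mapsto(x|z)y$. On $S^2V$ the trace form becomes $-\{\,,\}$, and $d_{x,x}=(\sq+2)(x\otimes x)$. So \eqref{E:E7trace} says that $(\sq+2)^2=2(m+4)(\sq+2)$ on $S^2V$, that is,
\[
\sq^2=2(m+2)\sq+4(m+3)\quad\text{on }S^2V.
\]
We have $\ptr\sq=0$, since $q$ is symmetric and the cup is skew. The symmetrizer has partial trace $\frac12(6m+9)$. Hence $\ptr\sq^2$ is the scalar $\sigma=6(m+3)(2m+3)$.

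Since $\partial Q=4\hat x$ and $\partial^2Q=12\sq(x\otimes x)$, it follows from \eqref{E:hat} that
\begin{align*}
q(\partial Q,\partial Q,\partial Q,\partial Q)&=2304\,Q^3,\\
q(\partial^2Q,\partial Q,\partial Q)&=192\{\sq^2(x\otimes x),\hat x\otimes\hat x\}=384(3m+8)\,Q^2,\\
q(\partial^2Q,\partial^2Q)&=144\{\sq^3(x\otimes x),x\otimes x\}=576(m^2+5m+7)\,Q,\\
q(\partial^3Q,\partial Q)&=96\sigma(\hat x|x)=576(m+3)(2m+3)\,Q,\\
q(\partial^4Q)&=24\tr\sq^2=288(m+3)(2m+3)(3m+4).
\end{align*}
By the Leibniz rule these five terms occur with the coefficients $\ff4Q^{N-4}$, $6\ff3Q^{N-3}$, $3\ff2Q^{N-2}$, $4\ff2Q^{N-2}$, and $NQ^{N-1}$. Adding them gives the result.
\end{proof}

\subsection{Splitting in Type \texorpdfstring{$E_7$}{E7}}

\begin{proposition}\label{P:E7}
Theorem \ref{T:split} holds for $X=E_7$.
\end{proposition}

\begin{proof}
By Lemmas \ref{L:bfunction} and \ref{L:quartic} we may adjoin a vector $x_0$ with $Q(x_0)=-\frac13$. Put $u=x_0+\hat x_0$ and $v=\frac32(\hat x_0-x_0)$. By \eqref{E:hat},
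\[
d_{u,u}=d_{v,v}=0,\qquad (u|v)=1.
\]
Let $Z=d_{u,v}$. Then $Zu=-3u$ and $Zv=3v$. If $x$ lies in the complement of $u$ and $v$ for the skew form, then
\[
Zx=T(u,v,x),\qquad d_{u,x}v=Zx+x,\qquad d_{v,x}u=Zx-x.
\]
By \eqref{E:der}, $0=[d_{v,x},d_{u,u}]=2d_{u,Zx-x}$. Applying this to $v$ gives $Z^2x=x$. So
\[
V=\one u\oplus V_{-1}\oplus V_1\oplus\one v
\]
is the decomposition into eigenspaces of $Z$, and $T$ adds eigenvalues. The pairing $\langle\xi,x\rangle=(\xi|x)$ identifies $V_{-1}$ with $V_1^*$, so $\dim V_1=3m+3$.

For $x,y\in V_1$ and $\xi,\eta\in V_{-1}$ put
\[
x\times y=\tfrac12T(u,x,y),\quad \xi\times\eta=\tfrac12T(v,\xi,\eta),\quad E_x=\tfrac12d_{u,x},\quad F_\xi=\tfrac12d_{v,\xi}.
\]
The associated trilinear forms are symmetric. Using $q(u,v,x,\xi)=(x|\xi)$ we find
\begin{equation}\label{E:EF}
\begin{aligned}
E_xv&=x,& E_xy&=x\times y,& E_x\eta&=-\langle\eta,x\rangle u,& E_xu&=0,\\
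F_\xi u&=-\xi,& F_\xi\eta&=\xi\times\eta,& F_\xi y&=\langle\xi,y\rangle v,& F_\xi v&=0.
\end{aligned}
\end{equation}
By \eqref{E:E7trace}, $\tr(F_\xi E_x)=(m+4)\langle\xi,x\rangle$. The summands $\one v$ and $V_{-1}$ each contribute $\langle\xi,x\rangle$ to this trace, and $\one u$ contributes zero. This proves \eqref{E:E6trace} for $V_1$.

The exponentials of the nilpotent operators $E_x$ and $F_\xi$ are automorphisms of the structure. So for every $\theta\in\CC$ we have $d_{w,w}=0$ for both of the vectors
\begin{align*}
w=\exp(\theta E_x)v&=v+\theta x+\theta^2x^\#-\theta^3c(x)u,\\
w=\exp(\theta F_\xi)u&=u-\theta\xi-\theta^2\xi^\#-\theta^3c^*(\xi)v.
\end{align*}
The coefficients of $\theta^4$ give $d_{x^\#,x^\#}=4c(x)E_x$ and $d_{\xi^\#,\xi^\#}=-4c^*(\xi)F_\xi$. Applying these to $v$ and $u$, respectively, proves \eqref{E:E6adj}. Thus $V_1$ is an $E_6$-structure with parameter $m$, and we may split it by Proposition \ref{P:E6}.

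The components of $q$ which involve $u$ or $v$ are determined by $Z$, by $d_{u,u}=d_{v,v}=0$, and by \eqref{E:EF}. The only other component lies on $V_1^{\otimes2}\otimes V_{-1}^{\otimes2}$. It is determined by the coefficient of $\theta^2$ above, which gives $d_{x,x}=-4F_{x^\#}$. These formulas define $V_{E_7,m}$.
\end{proof}

\section{The \texorpdfstring{$\Web{E_8}$}{E8-Web} Category}\label{S:E8}

\subsection{Definition of \texorpdfstring{$\Web{E_8}$}{E8-Web}}

Put $h=3m+6$ and $\beta=m+4=(h+6)/3$. The number $h$ plays the role of the dual Coxeter number.

\begin{definition}
For $m\ne-4$, the category $\Web{E_8}_m$ is generated by an orthogonal object $\fg$ and an alternating trilinear form $([x,y],z)$. The relations are the Jacobi identity and
\begin{equation}\label{E:E8}
\dim\fg=\frac{2(h+1)(5h-6)}{h+6},\quad \tr(\ad_x^2)=2h(x,x),\quad \tr(\ad_x^4)=(h+6)(x,x)^2.
\end{equation}
\end{definition}

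\subsection{Implied Relations for \texorpdfstring{$\Web{E_8}$}{E8-Web}}

The Casimir operator $\sum\ad_{x_i}\ad_{x^i}$ acts on $\fg$ by $2h$. On $\fg\otimes\fg$ let $s$ be the flip and let $t=\sum\ad_{x_i}\otimes\ad_{x^i}$. Write $\cup$ and $\cap$ for the cup and cap, and put $\delta(z)=\sum x_i\otimes[z,x^i]$.

\begin{lemma}\label{L:t}
We have $t(1-s)=\delta\circ[\,,]$. On $S^2\fg$ we have
\begin{equation}\label{E:tquad}
(t-2)(t+\beta)=\beta\,\cup\circ\cap.
\end{equation}
\end{lemma}

\begin{proof}
View $x\otimes y$ as the map $z\mapsto(x,z)y$. Then $t(x\otimes y)$ is the map $z\mapsto[[x,z],y]$, and the first claim is the Jacobi identity. Next,
\[
(t(x\otimes x),y\otimes y)=([x,y],[x,y]),\qquad (t^2(x\otimes x),y\otimes y)=\tr(\ad_x^2\ad_y^2).
\]
Polarize the last relation in \eqref{E:E8}, and apply the middle one to $[x,y]$. This gives
\begin{align*}
4\tr(\ad_x^2\ad_y^2)+2\tr((\ad_x\ad_y)^2)&=3\beta\big(2(x,x)(y,y)+4(x,y)^2\big),\\
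2\tr((\ad_x\ad_y)^2)-2\tr(\ad_x^2\ad_y^2)&=2h([x,y],[x,y]).
\end{align*}
Subtracting yields \eqref{E:tquad}.
\end{proof}

Call $e\in\fg$ \emph{extremal} if $t(e\otimes e)=2e\otimes e$. Equivalently,
\begin{equation}\label{E:extremal}
[e,[e,y]]=-2(e,y)e.
\end{equation}
Apply $\ad$ to \eqref{E:extremal} and evaluate on $z$. The result is the identity (compare \cite{CSUW})
\begin{equation}\label{E:Premet}
[e,[y,[e,z]]]=(e,z)[e,y]+(e,y)[e,z]-(e,[y,z])e.
\end{equation}

\subsection{Clasps}

Let $A=\bigoplus A_N$ be the quotient of $S(\fg)$ by the ideal generated by $(t-2)S^2\fg$. Thus $A_N$ is the largest quotient of $\fg^{\otimes N}$ in $\hat\cC$ on which every $s_{ab}$ acts by $1$ and every $t_{ab}$ acts by $2$. The Lie algebra $\fg$ acts on $A_N$, with Casimir eigenvalue
\[
\chi_N=2N(N+h-1).
\]
The image $e$ of the generic vector is extremal in $\cC_A$. We regard $x\in A_1=\fg$ as the function $(x,e)$, and $A_N\otimes\fg$ as the $\fg$-valued functions of $e$ of degree $N$.

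Our aim is to show that $A_N$ is a summand of $\fg^{\otimes N}$ whose dimension is a nonzero scalar. Fix $N\ge1$. Number the factors of $\fg^{\otimes N}\otimes\fg$ by $1,\dots,N,0$, and let $\pi$ be the projection onto $A_N\otimes\fg$. The operator $\sum_at_{0a}$ induces an endomorphism $\tau$ of $A_N\otimes\fg$. The Casimir operator of $A_N\otimes\fg$ is $\chi_N+2h+2\tau$.

Consider the following equivariant maps to $A_N\otimes\fg$:
\[
\begin{aligned}
\iota(a)&=ae&&(a\in A_{N-1}),\\
\nu(a)&=\textstyle\sum(x_i\cdot a)\,x^i&&(a\in A_N),\\
\epsilon(ay)&=a[e,y]&&(a\in A_{N-1},\ y\in\fg).
\end{aligned}
\]
Define a filtration by $K_0=0$, $K_6=A_N\otimes\fg$, and
\begin{gather*}
K_1=\im\iota,\qquad K_2=K_1+\im\nu,\qquad K_3=K_2+\im\epsilon,\\
K_4=K_3+\im\pi(t_{01}-2)(1+s_{01}),\qquad K_5=K_4+\im\pi(1-s_{01}).
\end{gather*}
The last two images generate the kernel of the multiplication $A_N\otimes\fg\to A_{N+1}$, which is given by pairing with $e$. This kernel contains $K_3$. For $\nu$ and $\epsilon$ the reason is that $([e,y],e)=0$. For $\iota$ it is that $(e,e)=0$, which holds because $t\circ\cup=-2h\,\cup$ and $h\ne-1$. Hence $K_6/K_5=A_{N+1}$.

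\begin{lemma}\label{L:filtration}
We have $(\tau-\lambda_j)K_j\subseteq K_{j-1}$ for $j=1,\dots,6$, where
\[
(\lambda_1,\dots,\lambda_6)=\big({-2}(N+h-1),\ -h,\ -(N+h),\ -\beta,\ N-1,\ 2N\big).
\]
These six numbers are distinct.
\end{lemma}

\begin{proof}
Each difference of two of the numbers is $\pm(am+b)$ with rational $a\ge0$ and $b>0$, so it is nonzero. By induction on $j$, it suffices to show that $\tau-\lambda_j$ sends the image added at step $j$ into $K_{j-1}$. For $j=1,2$ this follows by comparing Casimir eigenvalues, and the case $j=6$ is clear.

\emph{The case $j=3$.} Let $a\in A_{N-1}$ be a product of linear functions, with gradient $\nabla a$. Then $\nu(a)=[\nabla a,e]$ and $\tau(ay)=[y,[e,\nabla a]]$, where $\nu$ and $\tau$ are taken in degree $N-1$. We have $(e,\nabla a)=(N-1)a$ and
\[
(e,y)[e,\nabla a]=-\nu\big((e,y)a\big)-a[e,y].
\]
So \eqref{E:Premet} gives $\epsilon\tau\equiv(N-2)\epsilon$ modulo $K_2$. Since $\epsilon$ commutes with the Casimir operator, $\tau\epsilon=\epsilon\tau-(h+2N-2)\epsilon$. Hence $\tau\epsilon\equiv-(N+h)\epsilon$.

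\emph{The case $j=4$.} Let $\pi_3$ be $\pi$ followed by the projection modulo $K_3$, and put $u_a=\pi_3t_{0a}$. The map $\pi_3$ kills $\cup$ and $\delta$ when they are placed in the factors $a$ and $0$. So Lemma \ref{L:t} gives
\begin{equation}\label{E:u}
u_as_{0a}=u_a,\qquad \pi_3(t_{01}+\beta)(t_{01}-2)(1+s_{01})=0.
\end{equation}
Suppose $N\ge2$. We have $u_2=u_1s_{12}$. Since $t_{12}$ commutes with $t_{01}+t_{02}$, we also have $(u_1+u_2)t_{12}=2(u_1+u_2)$. By Lemma \ref{L:t}, the map $(u_1-u_2)t_{12}=u_1t_{12}(1-s_{12})$ factors through $u_1\delta_{12}$. Apart from the functions coming from the other factors, $u_1\delta_{12}$ sends $z\otimes y$ to
\[
\sum([z,x^i],e)\,[[x_i,e],y]=[[[e,z],e],y]=2(e,z)[e,y],
\]
which lies in $\im\epsilon$. Therefore $u_1t_{12}=u_2t_{12}=u_1+u_2$. Using \eqref{E:u} we get
\[
u_2t_{01}=u_2s_{02}t_{01}=u_2t_{12}s_{02}=u_1s_{02}+u_2=u_2(1+s_{01}),
\]
where the last step uses $u_1s_{02}=u_1s_{01}s_{02}=u_1s_{12}s_{01}$. By symmetry,
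\[
u_a(t_{01}-2)(1+s_{01})=0\qquad\text{for all }a\ge2.
\]
Together with \eqref{E:u}, this shows that $\pi_3(\sum_at_{0a}+\beta)(t_{01}-2)(1+s_{01})=0$ for every $N\ge1$, as required.

\emph{The case $j=5$.} Let $\pi_4$ be $\pi$ modulo $K_4$. Then
\[
\pi_4t_{0a}=\tfrac12\pi_4t_{0a}(1+s_{0a})=\pi_4(1+s_{0a}).
\]
So $\pi_4t_{01}(1-s_{01})=0$. For $a\ge2$ we have $\pi_4s_{0a}(1-s_{01})=\pi_4(1-s_{1a})s_{0a}=0$, and hence $\pi_4t_{0a}(1-s_{01})=\pi_4(1-s_{01})$. Summing over $a$ gives the eigenvalue $N-1$.
\end{proof}

\begin{proposition}\label{P:clasp}
For each $N\ge0$ there is an idempotent $P_N=P_N^T$ on $\fg^{\otimes N}$ whose kernel is the kernel of $\fg^{\otimes N}\to A_N$. Moreover, $\ptr P_{N+1}=\kappa_NP_N$, where
\[
\kappa_N=\frac{(2N+3m+7)(N+3m+5)(2N+5m+8)(N+2m+4)}{(2N+3m+5)(N+1)(2N+m+4)(N+m+2)}\in\CC^\times.
\]
\end{proposition}

\begin{proof}
Take $P_0$ and $P_1$ to be identities, and note that $\kappa_0=\dim\fg$. Let $N\ge1$ and assume that $P_0,\dots,P_N$ have been constructed. Identify $A_N$ with the image of $P_N$. It is an orthogonal object, and $\tau=\tau^T$.

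By Lemma \ref{L:filtration}, $\tau$ has spectral projections $\Pi_1,\dots,\Pi_6$. They are polynomials in $\tau$, so $\Pi_j^T=\Pi_j$. The kernel of $\Pi_6$ is $K_5$. Hence $P_{N+1}=\Pi_6(P_N\otimes1)$ has the first property.

The images of $\Pi_1$ and $\Pi_2$ are $\im\iota$ and $\im\nu$. We have $\iota=(P_N\otimes1)(P_{N-1}\otimes\cup)$, so
\[
\iota^T\iota=\kappa_{N-1},\qquad \ptr(\iota\iota^T)=1,\qquad \nu^T\nu=\ptr(\nu\nu^T)=-\chi_N.
\]
Two idempotents which equal their transposes and have the same image are equal. Hence $\Pi_1=\iota\iota^T/\kappa_{N-1}$ and $\Pi_2=-\nu\nu^T/\chi_N$. Their partial traces are $1/\kappa_{N-1}$ and $1$.

Because $\ad_x$ is skew, $\tr\ad_x=0$ and $\tr(\ad_x\ad_y\ad_z)$ is alternating. By \eqref{E:E8} the latter equals $h([x,y],z)$. It follows that
\[
\ptr1=\dim\fg,\qquad \ptr\tau=0,\qquad \ptr\tau^2=2h\chi_N,\qquad \ptr\tau^3=-h^2\chi_N.
\]
Let $g(z)=(z-\lambda_3)(z-\lambda_4)(z-\lambda_5)$. Take the partial trace of $g(\tau)=\sum_jg(\lambda_j)\Pi_j$ and move $g(\lambda_2)$ to the other side. We obtain
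\begin{equation}\label{E:recursion}
g(\lambda_6)\ptr\Pi_6+\frac{g(\lambda_1)}{\kappa_{N-1}}=6(2h+1)N(N+h-1)+\tfrac23h(h+1)(5h-6).
\end{equation}
Since $g(\lambda_6)\ne0$, this shows that $\ptr\Pi_6$ is a scalar and determines it.

To see that the scalar is $\kappa_N$, put
\[
\Gamma(N)=(2N+h+1)(N+h-1)(N+\tfrac{5h}6-1)(N+\tfrac{2h}3).
\]
Factoring $g(\lambda_6)$ and $g(\lambda_1)$ gives
\[
g(\lambda_6)\kappa_N+\frac{g(\lambda_1)}{\kappa_{N-1}}=6\,\frac{\Gamma(N)-\Gamma(1-h-N)}{2N+h-1}.
\]
The right side is a quadratic polynomial in $N$ which is invariant under $N\mapsto1-h-N$. Its leading coefficient is $6(2h+1)$ and its constant term is $\frac23h(h+1)(5h-6)$. So it equals the right side of \eqref{E:recursion}.
\end{proof}

For $m=8$ the traces of $P_1$, $P_2$, $P_3$ are $248$, $27000$, $1763125$, which are the dimensions of the first three Cartan powers of $\mathfrak e_8$.

\begin{corollary}\label{C:sl2}
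In some extension, an $E_8$-structure has extremal vectors $e$ and $f$ with $(e,f)=1$.
\end{corollary}

\begin{proof}
Over $A\otimes A$ there are two extremal vectors $e$ and $f$. Put $z=(e,f)$. Then $z^N$ is the image of the cup of $\fg^{\otimes N}$ in $A_N\otimes A_N$. The form $(P_N-,-)$ descends to $A_N\otimes A_N$, and its value on $z^N$ is $\tr P_N=\kappa_0\cdots\kappa_{N-1}\in\CC^\times$. Invert $z$ by Lemma \ref{L:localize}, and replace $f$ by $f/z$.
\end{proof}

\subsection{Splitting in Type \texorpdfstring{$E_8$}{E8}}

\begin{proposition}\label{P:E8}
Theorem \ref{T:split} holds for $X=E_8$.
\end{proposition}

\begin{proof}
Adjoin $e$ and $f$ as in Corollary \ref{C:sl2}, and put $H=[e,f]$. By \eqref{E:extremal}, $(e,H,f)$ is an $\mathfrak{sl}_2$-triple. Its span is nondegenerate, with $(H,H)=2$. On the orthogonal complement we have $\ad_e^2=\ad_f^2=0$. Taking commutators gives $\ad_e(\ad_H+1)=\ad_f(\ad_H-1)=0$ there, and so $\ad_H^3=\ad_H$. Thus
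\[
\fg=(\mathfrak{sl}_2\otimes\one)\oplus\fh\oplus W\oplus\overline W,
\]
where $\fh$ centralizes the triple, $W$ has weight $1$, and $x\mapsto\bar x=[f,x]$ is an isomorphism from $W$ to $\overline W$ with inverse $\ad_e$. From $\tr\ad_H^2=4h$ we get $\dim W=2h-4=6m+8$.

For $x,y\in W$ we have $[x,y]=(x|y)e$, where $(x|y)=(\bar x,y)$ is a nondegenerate skew form. Put
\[
d_{x,y}=-2[\bar x,y]-(x|y)H.
\]
This has weight zero and is orthogonal to $H$, so it lies in $\fh$. Applying $\ad_f$ to $[x,y]=(x|y)e$ shows that $d_{x,y}=d_{y,x}$. Let $\fh$ act on $W$ by the bracket. The Jacobi identity for $\bar x$, $y$, $z$ reads
\[
d_{x,y}z-d_{x,z}y=(x|z)y-(x|y)z+2(y|z)x.
\]
Hence $T(x,y,z)=d_{x,y}z-(x|z)y-(y|z)x$ is symmetric. Since $\fh$ annihilates the skew form, $q(x,y,z,w)=(T(x,y,z)|w)$ is symmetric too. It satisfies \eqref{E:E7inv}, because $\fh$ acts by derivations which kill $e$ and $f$.

Let $a\in\fh$, and compare the coefficients of $\theta^2$ in
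\[
\tr\ad_{a+\theta H}^4=(h+6)\big((a,a)+2\theta^2\big)^2.
\]
This gives the first of the identities
\begin{equation}\label{E:index}
\tr_W(a^2)=(m+4)(a,a),\qquad (a,d_{z,w})=-2(az|w),
\end{equation}
and the second follows from invariance of the form. Together they give \eqref{E:E7trace}. Thus $W$ is an $E_7$-structure with parameter $m$, and we may split it by Proposition \ref{P:E7}.

By the first identity in \eqref{E:index}, the action $\fh\to W\otimes W^*$ is a split monomorphism. By the second, its transpose is a nonzero multiple of $d$, so $d\colon W\otimes W\to\fh$ is a split epimorphism. Hence $\fh$ is the span of the operators $d_{x,y}$ on $W=V_{E_7,m}\otimes\one$, with the commutator as bracket and $\tr_W/(m+4)$ as form. All remaining brackets and pairings are determined by the formulas above and by $\mathfrak{sl}_2$-equivariance. They define $V_{E_8,m}$, and this completes the proof of Theorem \ref{T:split}.
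\end{proof}

\section{Category Equivalences}

\subsection{The Standard Structures}\label{SS:models}

Let $\fg$ be $\mathfrak f_4$, $\mathfrak e_6$, $\mathfrak e_7$, or $\mathfrak e_8$, with the invariant form for which long roots have squared length $2$. The dual Coxeter number $h$ is $9$, $12$, $18$, or $30$, which is $3m+6$ for $m=1,2,4,8$. The first two relations in \eqref{E:E8} are standard. Every invariant quartic on $\fg$ is a multiple of $(x,x)^2$, and evaluating on the coroot of a long root gives the third relation. So $\fg$ is an $E_8$-structure in vector spaces.

The reductions in Propositions \ref{P:E8}, \ref{P:E7}, and \ref{P:E6} can be carried out without leaving vector spaces. Indeed, long root vectors are extremal, and $Q$ and $c$ are nonzero by Lemmas \ref{L:quartic} and \ref{L:Cayley}. So structures of all four types exist in vector spaces for $m\in\{1,2,4,8\}$.

Let $V$ be any such structure of type $X$. By Theorem \ref{T:split} there is a nonzero commutative $\CC$-algebra $R$ with $V\otimes R\cong V_{X,m}\otimes R$. The isomorphisms from $V$ to $V_{X,m}$ therefore form a nonempty scheme of finite type, and $V\cong V_{X,m}$ by the Nullstellensatz. Thus \emph{$V_{X,m}$ is an $X$-structure with parameter $m$, and up to isomorphism it is the only one in vector spaces.}

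These structures are the familiar ones. The space $V_{E_6,m}$ consists of the Hermitian $3\times3$ matrices over $D_m$ with the determinant, $V_{F_4,m}$ is its traceless part, and $V_{E_7,m}$ is the associated Freudenthal triple system. Their automorphism groups are classically known \cite{SV,Br,LM} and are as stated in the introduction.

\subsection{Putting Things Together}

\begin{proof}[Proof of Theorem \ref{T:equiv}]
Write $V=V_{X,m}$ and $G=G_{X,m}$. By Section \ref{SS:models}, evaluation on $V$ defines a tensor functor $\Phi$ from $\cC=\Kar(\Web{X}_m)$ to $\Rep G$. In particular, $\cC\ne0$.

\emph{Faithfulness.} Apply Theorem \ref{T:split} to the generating object of $\cC$. The resulting faithful functor $\cC\to\cC'$ is isomorphic to $Y\mapsto\Phi(Y)\otimes\one$. Hence $\Phi$ is faithful.

\emph{Fullness.} This is a standard argument. Let $\mathbf T$ be the vector space of all tuples of tensors on $V$ having the same shapes as the generating morphisms. The relations define a closed subvariety $\mathbf Z\subset\mathbf T$. By the uniqueness in Section \ref{SS:models}, $\mathbf Z$ is a single $GL(V)$-orbit, so $\mathbf Z\cong GL(V)/G$.

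A $G$-invariant tensor in $V^{\otimes a}\otimes(V^*)^{\otimes b}$ is therefore the value at the base point of an equivariant regular map on $\mathbf Z$. As $GL(V)$ is reductive, this map extends to an equivariant polynomial map on $\mathbf T$. By the first fundamental theorem for $GL(V)$, such a map is a linear combination of contractions of copies of the generating tensors and the identity. Each such contraction is the image of a web.

\emph{Essential surjectivity.} The group $G$ is reductive by Matsushima's criterion, since $GL(V)/G$ is affine. As $V$ is a faithful module, every simple $G$-module is a summand of some $V^{\otimes a}\otimes(V^*)^{\otimes b}$.
\end{proof}

\subsection{The Exceptional Series}

\begin{proof}[Proof of Theorem \ref{T:vanish}]
The first claim is Theorem \ref{T:split} applied to $\Kar(\Web{X}_m)$. For the second, regard $m$ as an indeterminate. The presentation is defined over $R=\QQ[m,(m+4)^{-1}]$, and its morphism spaces commute with base change. By the first claim, the empty web becomes zero when $m$ is specialized to a transcendental number. It is therefore already zero over $\QQ(m)$, and so it is annihilated by a nonzero element of $R$. Away from the finitely many zeros of that element, the unit object is zero, and hence so is the category.
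\end{proof}

Deligne's conjecture \cite{De2} predicts a semisimple tensor category over $\QQ(h)$ which specializes to the representation categories of the groups in the exceptional series. In particular, it would contain a Lie algebra with the properties listed below. We normalize the Casimir operator to act on $\fg$ by $1$.

\begin{corollary}\label{C:Deligne}
Let $h$ be an indeterminate. No nonzero $\QQ(h)$-linear additive rigid symmetric monoidal category contains a Lie algebra $\fg$ such that
\begin{enumerate}
\item the Killing form is nondegenerate and $\dim\fg=2(h+1)(5h-6)/(h+6)$;
\item $S^2\fg=\one\oplus Y_2\oplus Y_2^*$, where $\one$ is the image of the cup and the Casimir operator acts on $Y_2$ and $Y_2^*$ by $2+\frac2h$ and $\frac53-\frac2h$.
\end{enumerate}
Hence Deligne's conjecture is false.
\end{corollary}

\begin{proof}
Given such a Lie algebra, let $(\,,)$ be the Killing form divided by $2h$. Then $t$ acts on the three summands of $S^2\fg$ by $-2h$, $2$, and $-\beta$. Since $(2h+2)(2h-\beta)=\beta\dim\fg$, relation \eqref{E:tquad} holds. Pairing it with $x\otimes x$ on both sides gives $\tr\ad_x^4=(h+6)(x,x)^2$. Now extend scalars along an embedding $\QQ(h)\to\CC$ and pass to the idempotent completion. We obtain an $E_8$-structure with transcendental parameter in a nonzero tensor category, contrary to Theorem \ref{T:split}.
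\end{proof}

\begin{thebibliography}{CSUW}

\bibitem[BERT]{BERT} E. Bodish, B. Elias, D. E. V. Rose, and L. Tatham, \emph{Type C webs}, arXiv:2103.14997.

\bibitem[BK]{BK} G. C. Brown and J. R. Kujawa, \emph{Webs of type Q}, arXiv:1801.00045.

\bibitem[Br]{Br} R. B. Brown, \emph{Groups of type $E_7$}, J. Reine Angew. Math. \textbf{236} (1969).

\bibitem[Ca]{Ca} \'E. Cartan, \emph{Sur des familles remarquables d'hypersurfaces isoparam\'etriques dans les espaces sph\'eriques}, Math. Z. \textbf{45} (1939).

\bibitem[CKM]{CKM} S. Cautis, J. Kamnitzer, and S. Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. \textbf{360} (2014).

\bibitem[CdM]{CdM} A. M. Cohen and R. de Man, \emph{Computational evidence for Deligne's conjecture regarding exceptional Lie groups}, C. R. Acad. Sci. Paris S\'er. I \textbf{322} (1996).

\bibitem[CSUW]{CSUW} A. M. Cohen, A. Steinbach, R. Ushirobira, and D. Wales, \emph{Lie algebras generated by extremal elements}, J. Algebra \textbf{236} (2001).

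\bibitem[Co]{Co} K. Coulembier, \emph{Tensor ideals, Deligne categories and invariant theory}, Selecta Math. \textbf{24} (2018).

\bibitem[Cv]{Cv} P. Cvitanovi\'c, \emph{Group Theory: Birdtracks, Lie's, and Exceptional Groups}, Princeton University Press, 2008.

\bibitem[DKM]{DKM} N. Davidson, J. R. Kujawa, and R. Muth, \emph{Webs of type P}, arXiv:2109.03410.

\bibitem[De1]{De1} P. Deligne, \emph{Cat\'egories tannakiennes}, The Grothendieck Festschrift, Vol. II, Birkh\"auser, 1990.

\bibitem[De2]{De2} P. Deligne, \emph{La s\'erie exceptionnelle de groupes de Lie}, C. R. Acad. Sci. Paris S\'er. I \textbf{322} (1996).

\bibitem[DG]{DG} P. Deligne and B. H. Gross, \emph{On the exceptional series, and its descendants}, C. R. Math. Acad. Sci. Paris \textbf{335} (2002).

\bibitem[GSZ]{GSZ} R. Gandhi, A. Savage, and K. Zainoulline, \emph{Diagrammatics for $F_4$}, arXiv:2107.12464.

\bibitem[Ki]{Ki} T. Kimura, \emph{The $b$-functions and holonomy diagrams of irreducible regular prehomogeneous vector spaces}, Nagoya Math. J. \textbf{85} (1982).

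\bibitem[Ku]{Ku} G. Kuperberg, \emph{Spiders for rank $2$ Lie algebras}, Comm. Math. Phys. \textbf{180} (1996).

\bibitem[LM]{LM} J. M. Landsberg and L. Manivel, \emph{Triality, exceptional Lie algebras and Deligne dimension formulas}, Adv. Math. \textbf{171} (2002).

\bibitem[LZ]{LZ} G. I. Lehrer and R. B. Zhang, \emph{The Brauer category and invariant theory}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[MST]{MST} K. Morrison, N. Snyder, and D. P. Thurston, \emph{Towards the quantum exceptional series}, arXiv:2402.03637.

\bibitem[Ro]{Ro} M. Rost, \emph{On the dimension of a composition algebra}, Doc. Math. \textbf{1} (1996).

\bibitem[SW]{SW} A. Savage and B. W. Westbury, \emph{Quantum diagrammatics for $F_4$}, arXiv:2204.11976.

\bibitem[SV]{SV} T. A. Springer and F. D. Veldkamp, \emph{Octonions, Jordan Algebras and Exceptional Groups}, Springer, 2000.

\bibitem[Th]{Th} D. P. Thurston, \emph{The $F_4$ and $E_6$ families have only a finite number of points}, unpublished preprint, 2004.

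\bibitem[Vo]{Vo} P. Vogel, \emph{Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra \textbf{215} (2011).

\bibitem[YA]{YA} K. Yamaguti and H. Asano, \emph{On the Freudenthal's construction of exceptional Lie algebras}, Proc. Japan Acad. \textbf{51} (1975).

\end{thebibliography}

\end{document}
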